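\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem*{thm}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\F}{\mathbb{F}}

\begin{document}

\title[]{Infinite $g$-Sidon sets \\ beyond the Erd\H{o}s--R\'enyi exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A set of integers is $g$-Sidon if no integer has more than $g$ representations as a sum of two of its elements. For every large $g$ we construct an infinite $g$-Sidon set $A$ with
$$ |A \cap [1,x]| \geq x^{1/2-\varepsilon} \quad \mbox{for all large } x, \qquad \varepsilon = g^{-c \log\log g},$$
where $c>0$ is absolute. Since the work of Erd\H{o}s and R\'enyi in 1960, the best known loss $\varepsilon$ in the exponent has been of order $1/g$. We obtain the same superpolynomial improvement for sums of $h$ elements, for every $h$. The sets are built from curves over finite fields of very different sizes. B\'ezout's theorem controls most digits of a representation, and randomness is needed only for the leading ones.
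\end{abstract}
\maketitle

\section{Introduction}

\subsection{Sidon sets.}
We say that $A \subset \mathbb{N}$ is $g$-Sidon if, for each integer $m$, the equation $a+a'=m$ has at most $g$ solutions $(a,a') \in A \times A$. For even $g$ these are the $B_2[g/2]$ sets. Sidon asked how dense such a set can be, and the question has a finite and an infinite version.

In the finite version the order of magnitude is known. Cilleruelo, Ruzsa \& Vinuesa \cite{crv} proved that the largest $g$-Sidon subset of $\{1,\dots,N\}$ has $(\sigma+o(1))\sqrt{gN}$ elements as first $N$ and then $g$ tend to infinity. Here $\sigma$ is the constant of Schinzel \& Schmidt \cite{ss}, the supremum of $\int f$ over nonnegative functions $f$ on $[0,1]$ with $f*f \leq 1$. Matolcsi \& Vinuesa \cite{mv} showed that $\sigma \geq 1.1509$, and Cloninger \& Steinerberger \cite{cs} that $\sigma \leq 1.25$. See \cite{kp} for more recent numerical work.

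\subsection{The problem on the half-line.}
The infinite version asks for a single $g$-Sidon set whose counting function $A(x) = |A \cap [1,x]|$ is large for all large $x$. The continuous problem gives no obstruction to growth of order $\sqrt{x}$, because $f(x) = (\pi x)^{-1/2}$ satisfies $f*f=1$ on all of $(0,\infty)$. For sets of integers, however, even the exponent is unknown. Put
$$ \theta(g) = \sup_{A \text{ is $g$-Sidon}} \ \liminf_{x \rightarrow \infty} \frac{\log A(x)}{\log x}.$$
Counting gives $\theta(g) \leq 1/2$, and Erd\H{o}s conjectured that equality holds already for $g=2$ (see \cite{pliego}). For even $g$ the following lower bounds are known:
\begin{align*}
\theta(g) &\geq 1/3 &&\mbox{greedy algorithm}\\
&\geq \sqrt{2}-1 &&\mbox{Ruzsa \cite{ruzsa}}\\
&\geq \frac12 - \frac{1}{g+2} &&\mbox{Erd\H{o}s \& R\'enyi \cite{er}}\\
&\geq \frac12 - \frac{1}{2g+2} &&\mbox{Cilleruelo \cite{cil1}.}
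\end{align*}
Ruzsa's bound is still the record for $g=2$ (see \cite{ob}). Pliego \cite{pliego} removed a logarithmic factor from the counting function in Cilleruelo's result.

For sums of $h$ elements the largest possible exponent is $1/h$. Vu \cite{vu} proved that the exponent $1/h - \varepsilon$ can be reached with a bounded number $g$ of representations, and Cilleruelo, Kiss, Ruzsa \& Vinuesa \cite{ckrv} showed that $g = O_h(1/\varepsilon)$ suffices. All these results for large $g$ start from a random set with independent elements, and in none of them is the loss in the exponent of smaller order than $1/g$.

\subsection{The result.}
We show that the loss decays faster than every power of $g$.

\begin{thm}
There is an absolute constant $c>0$ such that for every sufficiently large $g$ there is a $g$-Sidon set $A \subset \mathbb{N}$ with
$$ A(x) \geq x^{\frac12 - g^{-c\log\log g}} \qquad \mbox{for all sufficiently large } x.$$
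\end{thm}

In other words, the exponent $1/2-\varepsilon$ requires only $\varepsilon^{-o(1)}$ representations in place of $O(1/\varepsilon)$. We do not reach the exponent $1/2$ for any fixed $g$, and the theorem gives nothing new for small $g$.

Several of our tools have a history. The use of the parabola goes back to Erd\H{o}s \& Tur\'an \cite{et}, and sums of different parabolas are central to \cite{crv}. Ruzsa \cite{ruzsa} and Cilleruelo \cite{cil2} build infinite Sidon sets from strings of digits that are added without carries. Algebraic finiteness statements replace probabilistic estimates in the work of Koll\'ar, R\'onyai \& Szab\'o \cite{krs}, Dvir \& Lovett \cite{dl} and Bukh \cite{bukh}. The proof of Lemma \ref{lem:random} is a variant of the disjointness argument of Erd\H{o}s \& Tetali \cite{ete}. The new ingredient is a way of distributing the digits among a few finite fields so that elements of any two sizes are compatible.

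\section{Some intuition}

Suppose that each integer $n$ is selected independently with probability $n^{-1/2-\varepsilon}$. Then $m$ has about $m^{-2\varepsilon}$ representations on average, and it has $g/2$ disjoint ones with probability about $m^{-\varepsilon g}$. A union bound over all $m$ therefore needs $g > 1/\varepsilon$. We will arrange for the union bound to run over far fewer cases. The argument works for any number of summands, and the theorem above is the case $h=2$ of the following one.

\begin{thm}[Full result]
For every $h \geq 2$ there is $c_h>0$ such that the following holds for every sufficiently large $g$. There is a set $A \subset \mathbb{N}$ such that every integer has at most $g$ representations $a_1+\dots+a_h$ with $(a_1,\dots,a_h) \in A^h$, and
$$ A(x) \geq x^{\frac1h - g^{-c_h\log\log g}} \qquad \mbox{for all sufficiently large } x.$$
\end{thm}

Here is an informal account for $h=2$. Fix a very large prime $p$ and think of an integer as a string of digits from $\F_p^2$. We need a set $X_n$ of roughly $p^n$ strings of length $n$, for a sequence of lengths with consecutive ratios about $1+\varepsilon$. For one length we could use the parabola $\{(x,x^2): x \in \F_{p^n}\}$. The difficulty lies in the sums $X_n+X_{n'}$ with $n'$ slightly smaller than $n$, since the two fields are unrelated.

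We therefore cut the positions $0,\dots,n-1$ into $d$ blocks whose lengths decrease by a factor of about $b$ each time, and put a parabola on each block. This uses all but a proportion $\varepsilon \approx b^{1-d}$ of the positions. Every block that two lengths have in common multiplies the number of representations by at most a constant. The cuts are chosen so that $n$ and $n'$ have nearly the same blocks outside the last $b^{O(1)}(n-n')$ positions.

On these last positions we use randomness. Each block adds a random function of its contents to the final digits of the string. The shorter string does not reach the final digits of the longer one, so they act as a check, which a candidate passes with probability at most $p^{-(n-n')/b^{O(1)}}$. The union bound now runs over only $p^{b^{O(1)}(n-n')}$ cases. It leaves $b^{O(1)}$ representations, however small $(n-n')/n$ may be.

As $n$ grows, the cuts between long blocks must move from time to time, and then the fields change. We arrange that at most one such cut moves between $n'$ and $n$. The blocks on either side of it, before and after the move, are extensions of degree $O(b^2)$ of a common field. Over that field we face quadratic equations in $O(b^2)$ unknowns. If the parabolas used for $n$ and $n'$ have different axes, these equations have no solutions at infinity, and B\'ezout's theorem leaves $e^{O(b^2)}$ possibilities. Altogether
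$$ g = e^{O(d+b^2)} \qquad \mbox{and} \qquad \varepsilon \approx b^{1-d},$$
and we take $d=b^2$.

\section{Details and Proofs}

Fix $h \geq 2$ and an even integer $b \geq 3h$, and put
$$ d = b^2, \qquad \delta = b^{-d}, \qquad t = 4hb^5.$$
Then fix a prime $p$ so large that
\begin{equation}\label{eq:p}
(1+\delta)^p \geq \log_2 p \qquad \mbox{and} \qquad p^{\delta/(2b^4)} \geq (2h)^h (ht)^{hd}.
\end{equation}
In particular $p > \max(h,4)$. The number of representations will not depend on $p$.

\subsection{Sums of curves.}
For $\alpha \in \F_p$ and $0 \leq i < h$, let $v_{\alpha,i} \in \F_p^h$ be the vector whose $j$-th entry, $0 \leq j<h$, is the coefficient of $(T-\alpha)^i$ in the expansion of $T^j$ about $\alpha$. If the integers $\mu_\alpha \geq 0$ have sum at most $h$, then
\begin{equation}\label{eq:hermite}
\mbox{the vectors } v_{\alpha,i} \quad (\alpha \in \F_p,\ 0 \leq i < \mu_\alpha) \quad \mbox{are linearly independent.}
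\end{equation}
Indeed, by the Chinese remainder theorem the corresponding Taylor coefficients of a polynomial of degree less than $h$ can be prescribed freely. For an element $x$ of a commutative $\F_p$-algebra $R$, define
$$ \gamma_\alpha(x) = \sum_{i=0}^{h-1} x^{h-i}\, v_{\alpha,i} \in R^h.$$
By \eqref{eq:hermite} the map $\gamma_\alpha$ is injective. For $h=2$ it is the parabola $(x^2, \alpha x^2+x)$. The first lemma allows the summands to use unrelated multiplications on the same vector space.

\begin{lemma}\label{lem:bezout}
Let $F$ be a finite field of characteristic $p$, let $W$ be a finite-dimensional vector space over $F$, and let $s \leq h$. For $1 \leq \nu \leq s$, let $\alpha_\nu \in \F_p$, and let $R_\nu \subset W$ be a subspace with an $F$-bilinear multiplication that makes it a (possibly empty) product of fields. Assume that $R_\nu$ and $R_{\nu'}$ are the same algebra whenever $\alpha_\nu = \alpha_{\nu'}$. Then for each $w \in W^h$ the equation
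$$ \sum_{\nu=1}^{s} \gamma_{\alpha_\nu}(x_\nu) = w, \qquad x_\nu \in R_\nu,$$
in which the powers of $x_\nu$ are taken in $R_\nu$, has at most $h^{h \dim_F W}$ solutions.
\end{lemma}

\begin{proof}
This is a system of polynomial equations over $F$, of degree at most $h$, in $D \leq h\dim_F W$ unknowns. We use B\'ezout's inequality in the following form: if such a system has finitely many solutions over the algebraic closure $\overline{F}$, then it has at most $h^D$. (Apply \cite[Example 12.3.1]{fulton} to $D$ generic linear combinations of the equations.) It remains to prove finiteness.

Extend scalars to $\overline{F}$. Each $R_\nu$ becomes a product of copies of $\overline{F}$ with coordinatewise multiplication. For a Laurent series $y$ in a variable $z$, with coefficients in a vector space over $\overline{F}$, put $\|y\| = 2^{-\operatorname{ord} y}$. This norm is ultrametric, and it is preserved by injective $\overline{F}$-linear maps.

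Suppose that the solution set is infinite. Then it contains an affine curve, and some coordinate has a pole on the smooth projective model of that curve. Expanding at the pole gives a solution in Laurent series with $\max_\nu \|x_\nu\|>1$. For each $\alpha$ occurring among the $\alpha_\nu$, let $\mu_\alpha$ be its multiplicity and set
$$ P_{\alpha,e} = \sum_{\nu:\, \alpha_\nu = \alpha} x_\nu^e, \qquad \rho_\alpha = \max_{\nu:\, \alpha_\nu = \alpha}\|x_\nu\|.$$
Clearly $\|P_{\alpha,e}\| \leq \rho_\alpha^e$. We claim that if $\rho_\alpha>1$, then equality holds for some $e$ with $h-\mu_\alpha < e \leq h$.

To see this, choose a coordinate of the common algebra in which the maximum $\rho_\alpha$ is attained. Consider those $x_\nu$ that attain it in this coordinate. Let $\xi_1,\dots,\xi_l \neq 0$ be the distinct leading coefficients that they have there, and let $m_1,\dots,m_l$ be their multiplicities. If the claim fails, then $\sum_j m_j \xi_j^e = 0$ for $\mu_\alpha \geq l$ consecutive values of $e$. Since $1 \leq m_j \leq h<p$, this contradicts the nonvanishing of the Vandermonde determinant.

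Now write the equation as
$$ \sum_\alpha \sum_{i<\mu_\alpha} P_{\alpha,h-i}\,v_{\alpha,i} = w - \sum_\alpha \sum_{\mu_\alpha \leq i<h} P_{\alpha,h-i}\,v_{\alpha,i}.$$
By \eqref{eq:hermite}, the left side has norm $\Lambda = \max_{\alpha}\max_{i<\mu_\alpha}\|P_{\alpha,h-i}\|$. By the claim, $\Lambda \geq \rho_\alpha^{h-\mu_\alpha+1}$ whenever $\rho_\alpha>1$, and in particular $\Lambda>1$. On the right side, $\|w\| \leq 1$ and every other term has norm at most $\max(1,\rho_\alpha)^{h-\mu_\alpha} < \Lambda$. This is a contradiction.
\end{proof}

\subsection{Cutting into blocks.}
Let $N_1 = b^{d+2}$ and $N_{\ell+1} = \lceil (1+\delta)N_\ell \rceil$. We call these numbers \emph{lengths}. For $k \geq 0$ and $n>0$ define the cuts and the blocks of scale $k$ by
$$ u_k(n) = b^k \max\left(0, \left\lfloor \frac{n}{b^k} - \frac12 \right\rfloor\right), \qquad I_k(n) = [u_{k+1}(n), u_k(n)).$$
Half-open intervals of positions are understood as sets of integers. The scale $k$ is \emph{active} for a length $n$ if $b^k \geq \delta n$ and $I_k(n)$ is nonempty. An active scale satisfies $k \geq 2$, and we put
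$$ J_k(n) = [n - b^{k-2}, n).$$
The shift by $1/2$ in the definition of $u_k$ keeps cuts of different scales from moving at the same time.

\begin{lemma}\label{lem:blocks}
Let $n$ be a length.
\begin{enumerate}
\item[(a)] For all $k$ we have $u_{k+1}(n) \leq u_k(n) \leq n$ and $n-u_k(n) < \frac32 b^k$.
\item[(b)] At most $d$ scales are active. Their blocks partition an initial interval of at least $(1-\frac32 b\delta)n$ positions.
\item[(c)] If $k$ is active, then $J_k(n) \subset [u_{k-1}(n),n)$.
\item[(d)] If $0<n'<n$ and $2(n-n')<b^m$, then at most one of the functions $u_k$ with $k \geq m$ is nonconstant on $[n',n]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By definition $0 \leq n-u_k(n)<\frac32 b^k$, and $n-u_k(n) \geq \frac12 b^k$ whenever $u_k(n)>0$. Since $b \geq 3$, this gives (a).

If $k$ is active, then $u_k(n)>0$, so $b^{-d}n \leq b^k<n$. This leaves at most $d$ values of $k$. The active blocks partition $[0,u_\kappa(n))$, where $\kappa$ is the least integer with $b^\kappa \geq \delta n$. As $b^\kappa<b\delta n$, part (b) follows from (a). For active $k$ we also have $u_{k-1}(n)>0$, so $n-u_{k-1}(n) \geq \frac12 b^{k-1} \geq b^{k-2}$. This is (c).

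Finally, $u_k$ jumps only at points of $b^k(\mathbb{Z}+\frac12)$. Since $b$ is even, $u_{k'}$ jumps only at points of $b^k\mathbb{Z}$ when $k'>k$. For $k \geq m$ these two sets are at distance $\frac12 b^k > n-n'$, which proves (d).
\end{proof}

\subsection{The construction.}
Let $F_k$ be the subfield of $\overline{\F}_p$ with $p^{b^k}$ elements, and let $E = \bigcup_k F_k$. Choose $\omega_k$ with $F_{k+1} = F_k(\omega_k)$. For an integer $i \geq 0$ with base $b$ expansion $i = \sum_k i_kb^k$, put $e_i = \prod_k \omega_k^{i_k}$. Then $e_0,\dots,e_{b^k-1}$ is a basis of $F_k$ over $\F_p$, and so $e_0,e_1,\dots$ is a basis of $E$. For an interval $I$ write
$$ E_I = \operatorname{span}_{\F_p}\{e_i : i \in I\}, \qquad V_I = E_I^h, \qquad V = E^h.$$
We regard an element of $V$ as a finitely supported string with one digit from $\F_p^h$ at each position $i \geq 0$.

Suppose that $I$ is nonempty and that its endpoints are multiples of $b^k$. Then $E_I$ is an $F_k$-subspace of $E$, because $e_{jb^k+i} = e_{jb^k}e_i$ for $i<b^k$. For each such pair $(I,k)$, fix an $F_k$-linear bijection between $E_I$ and the extension of $F_k$ of degree $|I|/b^k$. Transporting the multiplication turns $E_I$ into a field $K_{I,k}$. Its multiplication is bilinear over $F_k$, and hence over every subfield of $F_k$.

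The length $n=N_\ell$ receives the \emph{label} $\alpha(n) = \ell \bmod p$. For every length $n$ and every scale $k$ that is active for $n$, choose a function
$$ f_{n,k}: E_{I_k(n)} \rightarrow V_{J_k(n)}$$
at random, with all values of all these functions independent and uniformly distributed. Set
$$ \phi_{n,k}(x) = \gamma_{\alpha(n)}(x) + f_{n,k}(x) \qquad \mbox{for } x \in K_{I_k(n),k},$$
and
$$ X_n = \Big\{ \sum_k \phi_{n,k}(x_k) : x_k \in K_{I_k(n),k} \Big\} \subset V_{[0,n)}.$$
Here and below, sums over $k$ include only active scales. Lemma \ref{lem:blocks}(c) gives the following triangular structure:
\begin{equation}\label{eq:tri}
\gamma_{\alpha(n)}(x) \mbox{ is supported on } I_k(n), \mbox{ and } f_{n,k}(x) \mbox{ is supported on } [u_{k-1}(n),n).
\end{equation}

Given lengths $n_1 \geq \dots \geq n_s$ with $1 \leq s \leq h$, and given $w \in V$, we have to bound the number of solutions $(x_{\nu,k})$ of
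\begin{equation}\label{eq:main}
\sum_{\nu=1}^{s}\sum_k \phi_{n_\nu,k}(x_{\nu,k}) = w.
\end{equation}

When $n_1>n_s$, we attach three integers $m$, $k_0$ and $r$ to the tuple of lengths. First, define $m$ by
$$ b^{m-1} \leq 2(n_1-n_s)<b^m.$$
Since $n_s \leq n_1/(1+\delta)$, we have
\begin{equation}\label{eq:m}
b^m > \delta n_1.
\end{equation}
Second, use Lemma \ref{lem:blocks}(d) to choose $k_0 \in \{m,m+1\}$ such that $u_{k_0}$ is constant on $[n_s,n_1]$. Third, choose $r<s$ with $n_r-n_{r+1}$ as large as possible. As $b \geq 3h$,
\begin{equation}\label{eq:r}
n_r-n_{r+1} \geq \frac{b^{m-1}}{2h} \geq \frac32\, b^{m-2}.
\end{equation}

We call $n_\nu$ \emph{negligible} if $n_\nu \leq (1+\delta)^{-p}n_1$. Distinct lengths in the tuple that are not negligible have distinct labels. By \eqref{eq:p}, a negligible length satisfies $p^{n_\nu} \leq 2^{n_1}$ and $n_\nu \leq n_1/2$.

\subsection{Large scales.}
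The next lemma holds for every choice of the functions $f_{n,k}$.

\begin{lemma}\label{lem:large}
Consider equation \eqref{eq:main}.
\begin{enumerate}
\item[(a)] If $s=1$, there is at most one solution. Hence $|X_n| \geq p^{(1-3b\delta/2)n}$.
\item[(b)] If $n_1=n_s$, there are at most $h^{hd}$ solutions.
\item[(c)] If $n_1>n_s$, the family of unknowns $(x_{\nu,k})_{\nu \leq s,\, k \geq k_0}$ takes at most $h^{3hd}$ values on the set of solutions.
\end{enumerate}
\end{lemma}

\begin{proof}
We determine the unknowns in order of decreasing scale. Suppose that those of scale greater than $k$ have been fixed, and that $k$ is active for every $n_\nu$ with the same block $I=I_k(n_\nu)$. Restrict \eqref{eq:main} to the positions in $I$. By \eqref{eq:tri}, the terms of smaller scale and the random terms of scale $k$ vanish there. So the value of
$$ \sum_\nu \gamma_{\alpha(n_\nu)}(x_{\nu,k})$$
is known. Lemma \ref{lem:bezout} with $F=W=R_\nu=K_{I,k}$ leaves at most $h^h$ choices for the unknowns of scale $k$. If $s=1$ there is at most one choice, since $\gamma_\alpha$ is injective. Together with Lemma \ref{lem:blocks}(b), this proves (a) and (b).

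For (c) we may assume that $u_{k_0}(n_s)>0$, as otherwise there are no unknowns of scale at least $k_0$. Then $n_s \geq b^m>2(n_1-n_s)$, so no length in the tuple is negligible. By \eqref{eq:m}, every nonempty block of scale at least $k_0$ is active. By Lemma \ref{lem:blocks}(d), the cuts $u_k(n_\nu)$ with $k \geq k_0$ do not depend on $\nu$, with at most one exception $k>k_0$. The step above therefore applies to all scales from $k_0$ upwards, apart from $k$ and $k-1$ for the exceptional $k$. It is used at most $d$ times.

We treat the scales $k$ and $k-1$ together. The interval
$$ I = I_k(n_\nu) \cup I_{k-1}(n_\nu) = [u_{k+1}(n_\nu),u_{k-1}(n_\nu))$$
does not depend on $\nu$. By Lemma \ref{lem:blocks}(a), the space $W=E_I$ has dimension less than $\frac32 b^2$ over $F=F_{k-1}$. Let $R_\nu$ be $W$ with the multiplication given by the product of the fields on $I_k(n_\nu)$ and $I_{k-1}(n_\nu)$, omitting an empty block. By \eqref{eq:tri}, the terms of scale less than $k-1$ and the random terms of scales $k$ and $k-1$ vanish on $I$. The restriction of \eqref{eq:main} to $I$ is thus an equation of the form in Lemma \ref{lem:bezout}. Equal labels belong to equal lengths, and so to equal algebras. We get at most $h^{2hd}$ choices in this step, and at most $h^{hd}\cdot h^{2hd}$ in total.
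\end{proof}

\subsection{Intermediate scales.}
Let $n_1>n_s$. Once the unknowns of scale at least $k_0$ are fixed, \eqref{eq:main} becomes
\begin{equation}\label{eq:rest}
\sum_{\nu=1}^{s}\sum_{k<k_0} \phi_{n_\nu,k}(x_{\nu,k}) = w'.
\end{equation}
The left side is supported on $[u_{k_0}(n_1),n_1)$, which has fewer than $\frac32 b^{m+1}$ positions. This is what makes the union bound in the next proof short.

\begin{lemma}\label{lem:random}
Almost surely, the following holds for all but finitely many tuples of lengths $n_1 \geq \dots \geq n_s$ with $s \leq h$ and $n_1>n_s$. Let $q \leq r$, let $j$ be a scale that is active for $n_q$ with $m-2 \leq j<k_0$, and let $w' \in V$. Then $x_{q,j}$ takes at most $ht$ values on the set of solutions of \eqref{eq:rest}.
\end{lemma}

\begin{proof}
Fix the tuple, $q$ and $j$, and put $J=J_j(n_q)$. Since $m-2 \leq j \leq m$, the inequalities \eqref{eq:r} and \eqref{eq:m} give
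\begin{equation}\label{eq:J}
J \subset [n_s,n_1) \qquad \mbox{and} \qquad |J| \geq b^{m-4} > \delta n_1/b^4.
\end{equation}
Write $\mathbf{x} = (x_{\nu,k})_{\nu \leq s,\,k<k_0}$, and let
$$ \Gamma(\mathbf{x}) = \sum_{\nu}\sum_{k<k_0}\gamma_{\alpha(n_\nu)}(x_{\nu,k})$$
be the deterministic part of the left side of \eqref{eq:rest}.

\smallskip
\emph{Step 1.} We claim that for every finite $\F_p$-subspace $H \subset V$ containing $V_J$ and every $y \in V$,
\begin{equation}\label{eq:crude}
\frac{|\{\mathbf{x} : \Gamma(\mathbf{x}) \in y+H\}|}{|H|} \leq (2h)^{hn_1}p^{-|J|}.
\end{equation}
By splitting into cosets we may assume that $H=V_J$. The map $\Gamma$ is a sum of the form in Lemma \ref{lem:bezout}, with $F=\F_p$ and $W=E_{[0,n_1)}$, where $R_\nu$ is the product of the fields $K_{I_k(n_\nu),k}$ over the active $k<k_0$. We modify this sum by adding dummy unknowns from $E_J \cong \F_p^{J}$, which we give the coordinatewise multiplication.

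If $n_s$ is not negligible, replace $R_\nu$ by $R_\nu \times E_J$ for every $\nu$ with $n_\nu=n_s$. This product is a subspace of $W$, by \eqref{eq:J}.

If $n_s$ is negligible, fix the unknowns that belong to negligible lengths, which can be done in at most $2^{hn_1}$ ways, and absorb their terms into $y$. In their place add one summand with algebra $E_J$ and with a label different from all the remaining ones. Such a label exists because $p>h$.

In both cases Lemma \ref{lem:bezout} applies to the modified sum, so at most $h^{hn_1}|V_J|$ of its arguments are mapped into a given coset of $V_J$. The dummy unknowns can be chosen in at least $p^{|J|}$ ways, and they do not affect the coset. This proves \eqref{eq:crude}.

\smallskip
\emph{Step 2.} Fix $w'$. We say that $\mathbf{x}$ \emph{uses} the random variables $f_{n_\nu,k}(x_{\nu,k})$. Their values decide whether $\mathbf{x}$ solves \eqref{eq:rest}. Call a sequence $\mathbf{x}^1,\mathbf{x}^2,\dots$ \emph{fresh} if, for each $\tau$, the variable $f_{n_q,j}(x^\tau_{q,j})$ is used by none of $\mathbf{x}^1,\dots,\mathbf{x}^{\tau-1}$. This property does not depend on the random choices. Each $\mathbf{x}$ evaluates $f_{n_q,j}$ at no more than $h$ points. So if $x_{q,j}$ takes more than $ht$ values on the solutions, we can greedily select a fresh sequence of $t$ solutions.

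We bound the expected number of such sequences. Fix $\mathbf{x}^1,\dots,\mathbf{x}^{\tau-1}$ with $\tau \leq t$, and condition on the values of all variables that they use. Call these variables old and the others new. The \emph{pattern} of $\mathbf{x}$ records, for each of the at most $hd$ pairs $(\nu,k)$, whether $f_{n_\nu,k}(x_{\nu,k})$ is new and, if it is not, which old variable it is. Each pair allows at most $h(t-1)+1 \leq ht$ answers, so there are at most $(ht)^{hd}$ patterns.

Consider the fresh continuations $\mathbf{x}$ with a given pattern. The old variables contribute the same vector $y_0$ to \eqref{eq:rest} for all of them. The new variables are independent, each is uniform on a subspace $V_{J_k(n_\nu)}$, and each one that occurs does so with a multiplicity between $1$ and $h<p$. Their total contribution is therefore uniform on the sum $H$ of these subspaces. The space $H$ depends only on the pattern, and it contains $V_J$ by freshness. Hence $\mathbf{x}$ is a solution with conditional probability $1/|H|$ if $\Gamma(\mathbf{x}) \in w'-y_0+H$, and with probability zero otherwise. By \eqref{eq:crude}, the conditional expectation of the number of fresh continuations that are solutions is at most
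$$ (ht)^{hd}(2h)^{hn_1}p^{-|J|} \leq p^{-|J|/2},$$
where we used \eqref{eq:p} and \eqref{eq:J}. By induction on $\tau$, the expected number of fresh sequences of $t$ solutions is at most
$$ p^{-t|J|/2} \leq p^{-2hb^{m+1}}.$$

\smallskip
\emph{Step 3.} We only need to consider $w'$ supported on $[u_{k_0}(n_1),n_1)$, and there are at most $p^{3hb^{m+1}/2}$ of these. For the given tuple, $q$ and $j$, the conclusion therefore fails with probability at most
$$ p^{-hb^{m+1}/2} \leq p^{-\delta n_1}.$$
If $n_1=N_\ell$, there are $O_h(\ell^h)$ choices for the tuple, $q$ and $j$. Since $\sum_\ell \ell^h p^{-\delta N_\ell}$ converges, the Borel--Cantelli lemma completes the proof.
\end{proof}

\subsection{Conclusion of the argument.}
Fix functions $f_{n,k}$ as in Lemma \ref{lem:random}. Discard finitely many initial lengths, so that the conclusion of that lemma holds for all tuples of the remaining ones. Put
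$$ Q = h^{3hd}(ht)^{3h}.$$
We show by induction on $s$ that \eqref{eq:main} has at most $Q^{s-1}$ solutions. Lemma \ref{lem:large} gives this if $s=1$ or $n_1=n_s$, so assume that $n_1>n_s$. Write
$$y_\nu = \sum_k \phi_{n_\nu,k}(x_{\nu,k}).$$

By Lemma \ref{lem:large}(c), the unknowns of scale at least $k_0$ can be fixed in at most $h^{3hd}$ ways. By Lemma \ref{lem:random}, the at most $3h$ unknowns $x_{\nu,k}$ with $\nu \leq r$ and $m-2 \leq k<k_0$ can then be fixed in at most $(ht)^{3h}$ ways. The remaining terms of $y_1,\dots,y_r$ have scale $k \leq m-3$. By \eqref{eq:tri}, Lemma \ref{lem:blocks}(a) and \eqref{eq:r}, they are supported on positions at least
$$ u_{k+1}(n_\nu) > n_\nu - \tfrac32 b^{m-2} \geq n_{r+1}.$$
So each of these at most $Q$ choices determines $y_1+\dots+y_r$ on $[0,n_{r+1})$. The sum $y_{r+1}+\dots+y_s$ is supported on this interval, so \eqref{eq:main} determines it completely. Then $y_1+\dots+y_r$ is determined completely as well. Applying the induction hypothesis to the two partial sums, we find at most
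$$ Q \cdot Q^{r-1} \cdot Q^{s-r-1} = Q^{s-1}$$
solutions, as claimed.

It remains to turn strings into integers. Let $M=(h+1)(hp)^h$. Represent the coordinates of $y \in X_n$ by integers $y_{i,j} \in \{0,\dots,p-1\}$, where $0 \leq i<n$ is the position and $0 \leq j<h$. Define
$$ a(n,y) = M^n + (h+1)\sum_{i<n}\sum_{j<h} y_{i,j}(hp)^jM^i,$$
so that $M^n \leq a(n,y)<2M^n$. These integers are distinct. Let $A$ be the set of all of them, with $n$ running over the remaining lengths.

Read each base $M$ digit in the mixed radix $(h+1,hp,\dots,hp)$. No carry occurs when $h$ elements of $A$ are added. The places of radix $h+1$ show how many summands have each length, and the other places, reduced modulo $p$, give the sum of the strings in $V$. Consequently every integer has at most
$$ h!\,Q^{h-1} \leq e^{C_hb^2}$$
ordered representations as a sum of $h$ elements of $A$, where $C_h$ depends only on $h$.

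We now estimate the counting function. By \eqref{eq:p} we have $M \leq (2h)^hp^h \leq p^{(1+\delta)h}$. If $2M^{N_\ell} \leq x<2M^{N_{\ell+1}}$ with $\ell$ large, then $A(x) \geq |X_{N_\ell}|$. Since $N_{\ell+1}/N_\ell \rightarrow 1+\delta$, Lemma \ref{lem:large}(a) yields
$$ \liminf_{x \rightarrow \infty}\frac{\log A(x)}{\log x} \geq \frac{1-\frac32 b\delta}{h(1+\delta)^2} \geq \frac{1-\frac32 b\delta-2\delta}{h} > \frac1h - b\delta = \frac1h - b^{1-b^2}.$$

Finally, given a large $g$, let $b$ be the largest even integer with $C_hb^2 \leq \log g$. Then $b \geq 3h$ and $b^2 \geq (\log g)/(2C_h)$. Hence $b^{1-b^2} \leq g^{-c_h\log\log g}$ for a suitable $c_h>0$, and the set $A$ has both required properties. \qed

\begin{thebibliography}{99}

\bibitem{bukh} B. Bukh, Random algebraic construction of extremal graphs. Bull. Lond. Math. Soc. 47 (2015), 939--945.

\bibitem{cil1} J. Cilleruelo, Probabilistic constructions of $B_2[g]$ sequences. Acta Math. Sin. (Engl. Ser.) 26 (2010), 1309--1314.

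\bibitem{cil2} J. Cilleruelo, Infinite Sidon sequences. Adv. Math. 255 (2014), 474--486.

\bibitem{ckrv} J. Cilleruelo, S. Z. Kiss, I. Z. Ruzsa and C. Vinuesa, Generalization of a theorem of Erd\H{o}s and R\'enyi on Sidon sequences. Random Structures Algorithms 37 (2010), 455--464.

\bibitem{crv} J. Cilleruelo, I. Z. Ruzsa and C. Vinuesa, Generalized Sidon sets. Adv. Math. 225 (2010), 2786--2807.

\bibitem{cs} A. Cloninger and S. Steinerberger, On suprema of autoconvolutions with an application to Sidon sets. Proc. Amer. Math. Soc. 145 (2017), 3191--3200.

\bibitem{dl} Z. Dvir and S. Lovett, Subspace evasive sets. Proceedings of the 44th ACM Symposium on Theory of Computing (2012), 351--358.

\bibitem{er} P. Erd\H{o}s and A. R\'enyi, Additive properties of random sequences of positive integers. Acta Arith. 6 (1960), 83--110.

\bibitem{ete} P. Erd\H{o}s and P. Tetali, Representations of integers as the sum of $k$ terms. Random Structures Algorithms 1 (1990), 245--261.

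\bibitem{et} P. Erd\H{o}s and P. Tur\'an, On a problem of Sidon in additive number theory, and on some related problems. J. London Math. Soc. 16 (1941), 212--215.

\bibitem{fulton} W. Fulton, Intersection Theory. Second edition, Springer, Berlin, 1998.

\bibitem{kp} S. Kim and M. Pilanci, AI-assisted discovery of convex relaxations via dual agents. arXiv:2606.31182.

\bibitem{krs} J. Koll\'ar, L. R\'onyai and T. Szab\'o, Norm-graphs and bipartite Tur\'an numbers. Combinatorica 16 (1996), 399--406.

\bibitem{mv} M. Matolcsi and C. Vinuesa, Improved bounds on the supremum of autoconvolutions. J. Math. Anal. Appl. 372 (2010), 439--447.

\bibitem{ob} K. O'Bryant, On the thickness of infinite generalized Sidon sets, I. arXiv:2606.28651.

\bibitem{pliego} J. Pliego, On the Erd\H{o}s--Tur\'an conjecture and the growth of $B_2[g]$ sequences. arXiv:2405.04154.

\bibitem{ruzsa} I. Z. Ruzsa, An infinite Sidon sequence. J. Number Theory 68 (1998), 63--71.

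\bibitem{ss} A. Schinzel and W. M. Schmidt, Comparison of $L^1$- and $L^\infty$-norms of squares of polynomials. Acta Arith. 104 (2002), 283--296.

\bibitem{vu} V. H. Vu, On a refinement of Waring's problem. Duke Math. J. 105 (2000), 107--134.

\end{thebibliography}

\end{document}
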